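\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{pf}{{\noindent \bf Proof. }}{\hfill $\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\uin}{u^{\rm in}}
\newcommand{\uout}{u^{\rm out}}
\DeclareMathOperator{\spec}{sp}

\begin{document}

\begin{center}\large\bf
Almost global existence for nonlinear Klein--Gordon equations\\
on arbitrary bounded domains
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip5mm

\begin{center}
\begin{minipage}{125mm}
\footnotesize
{\sc Abstract.}
We consider semilinear Klein--Gordon equations with the Dirichlet condition on an arbitrary bounded open set, and with the Neumann condition on a bounded Lipschitz domain. For every mass outside a set of Hausdorff dimension zero and every $r$, sufficiently regular compatible data of size $\ep$ give solutions which remain of size $\ep$ up to time $\ep^{-r}$. There is no condition on the dimension, or on the parity or the growth of the nonlinearity. The fractional Leibniz rule fails at high regularity, and the proof avoids it by using only the time derivative, which is tangential to the boundary.
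\end{minipage}
\end{center}

\section{Introduction}

We consider small real solutions of the equation
\begin{equation}\label{KG}
\partial_t^2u+Au+mu=f(x,u),\qquad u(0)=u_0,\quad \partial_tu(0)=u_1,
\end{equation}
where $A$ is the Dirichlet Laplacian $A_D$ or the Neumann Laplacian $A_N$ on a bounded open set $\Omega\subset\R^n$, and $f$ vanishes to second order at $u=0$. For regular data of size $\ep$, the local theory gives a solution up to time $c\ep^{-1}$. The problem of almost global existence asks whether, for most masses $m$, the solution exists and stays small up to time $\ep^{-r}$ for every $r$. Linear waves do not decay in $\Omega$. Conservation of energy gives global solutions for subcritical powers, but it gives no uniform bound on higher norms, and it does not give regular solutions for supercritical powers.

The first results were obtained in one dimension by Bourgain~\cite{Bo}, Bambusi~\cite{Ba}, and Bambusi and Gr\'ebert~\cite{BaGr}. Zoll manifolds were treated by Bambusi, Delort, Gr\'ebert and Szeftel~\cite{BDGS}, following work of Delort and Szeftel~\cite{DS}. Tori were treated, with a loss of derivatives, by Bernier, Faou and Gr\'ebert~\cite{BFG}; see also Feola and Massetti~\cite{FM} for longer times. The closest work to ours is a paper by Bambusi, Bernier, Gr\'ebert and Imekraz~\cite{BBGI}, who proved almost global existence for almost every mass on every smooth compact manifold \emph{without boundary}.

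Much less is known when there is a boundary. The results at high regularity remove it by reflection, which needs a special domain and, in the Dirichlet case, a parity condition on $f$. Bernier and Gr\'ebert~\cite{BeGr} dispensed with the parity condition on an interval by working in the energy space, where they proved that the low actions are almost conserved. Their argument uses the algebra property of $H^1_0$ in one dimension. To our knowledge, almost global existence was open on general smooth domains, and the bound on high Sobolev norms was open even for $f=u^2$ on an interval with the Dirichlet condition.

The obstruction is explained by a paper of Iwabuchi~\cite{Iw} on the spaces $H^s_p(A)$ with norm $\|(1+A)^{s/2}g\|_{L^p}$. He showed in the half space that tangential derivatives preserve the boundary condition, whereas the normal derivative exchanges the Dirichlet and the Neumann conditions. For this reason the middle term in
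\begin{equation}\label{product}
A_D(g_1g_2)=(A_Dg_1)g_2-2\nabla g_1\cdot\nabla g_2+g_1(A_Dg_2)
\end{equation}
violates the Dirichlet condition, and the Leibniz rule in $H^s_p(A_D)$ holds only for $s<2+1/p$. The abstract theorem of \cite{BBGI} requires the nonlinearity to act on $H^s_2(A)$ for all large $s$, so it cannot be applied. Our approach parallels the positive half of Iwabuchi's observation. The cylinder $\R\times\Omega$ has a tangential derivative, namely $\partial_t$, whatever $\Omega$ is. We measure regularity and separate frequencies in this direction only.

Let us state the assumptions. Let $\Omega$ be a space of finite measure, and let $A$ be a non-negative self-adjoint operator on the real space $L^2(\Omega)$. We assume that for some integer $n\ge1$
\begin{equation}\label{H}
\|e^{-tA}g\|_{L^\infty}\le C\|g\|_{L^\infty},\quad
\|e^{-tA}g\|_{L^\infty}\le Ct^{-\frac n4}\|g\|_{L^2},\quad 0<t\le1 .
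\end{equation}
This holds for $A_D$ on every open subset of $\R^n$ of finite measure, and for $A_N$ on every bounded Lipschitz domain. It also holds for the corresponding real symmetric uniformly elliptic operators in divergence form with bounded measurable coefficients, and on compact Riemannian manifolds with or without boundary (see \cite{Da}). The spectrum of $A$ is discrete by Lemma~\ref{lem_GN}, and we write $\lambda_1<\lambda_2<\cdots$ for the distinct eigenvalues.

The real function $f(x,y)$ is assumed to be measurable in $x$ and smooth in $y$, with
\begin{equation}\label{f}
f(x,0)=\partial_yf(x,0)=0,\qquad
\sup_{x\in\Omega,\ |y|\le a}|\partial_y^jf(x,y)|<\infty\quad\text{for all }a,j .
\end{equation}

\vskip2mm
\noindent
{\bf Definition (Solutions and compatible data).}
{\it
{\rm (i)} A solution of \eqref{KG} on an interval $I\ni0$ is a real function in $C^2(I;L^\infty)\cap C(I;\cD(A))$ which satisfies \eqref{KG}.

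\noindent
{\rm (ii)} The data $(u_0,u_1)$ are compatible of order $\sigma$ if the recursion
\[
u_{j+2}:=-(A+m)u_j+\partial_t^j\Big[f\Big(x,\sum_{i\le j}\frac{t^i}{i!}u_i\Big)\Big]\Big|_{t=0}
\]
gives $u_j\in\cD(A)$ for $j\le\sigma-2$ and $u_j\in L^\infty$ for $j\le\sigma$.
}
\vskip2mm

Since $u_j=\partial_t^ju(0)$, compatibility is necessary for a solution to belong to $C^\sigma(I;L^\infty)$. Our main result reads as follows.

\begin{thm}\label{thm_main}
Assume \eqref{H}. There is a set $\mathcal M$ of Hausdorff dimension zero, depending only on $A$, with the following property. Let $m\in(-\lambda_1,\infty)\setminus\mathcal M$, let $f$ satisfy \eqref{f}, and let $r,k\in\mathbb N$. Then there exist $\sigma\in\mathbb N$ and $\ep_0,C>0$ such that the assertions below hold whenever $(u_0,u_1)$ is compatible of order $\sigma$ and
\[
\sum_{j\le\sigma}\|u_j\|_{L^\infty}\le\ep\le\ep_0 .
\]
\begin{enumerate}
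\item[(i)] The problem \eqref{KG} has a unique solution $u$ on $I=[-\ep^{-r},\ep^{-r}]$.
\item[(ii)] The solution belongs to $C^k(I;L^\infty)$, and
\[
\sum_{j\le k}\|\partial_t^ju(t)\|_{L^\infty}\le C\ep\qquad\text{for all }t\in I.
\]
\item[(iii)] If the data are compatible of every order, then $u\in C^\infty(I;L^\infty)$.
\end{enumerate}
\end{thm}

For example, let $A=A_D$ on any bounded open set and let $f=f(y)$. Data $(\ep v_0,\ep v_1)$ with $v_0,v_1\in C_0^\infty(\Omega)$ are compatible of every order, so their lifespan grows faster than every power of $\ep^{-1}$. On smooth domains the theorem gives bounds in the usual Sobolev spaces.

\begin{cor}\label{cor}
Let $\Omega\subset\R^n$ be a bounded smooth domain, let $A=A_D$ or $A_N$, and let $f\in C^\infty(\overline\Omega\times\R)$. Let $m,f,r,k$ be as in Theorem~\ref{thm_main}. Then there exist $\sigma,\ep_0,C$ with the following property. If
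\[
\|u_0\|_{H^{\sigma+n}(\Omega)}+\|u_1\|_{H^{\sigma+n}(\Omega)}\le\ep\le\ep_0
\]
and $u_0,\dots,u_{\sigma-2}$ satisfy the boundary condition, then the solution exists for $|t|\le\ep^{-r}$ and satisfies
\[
\|u(t)\|_{H^{k+1}(\Omega)}+\|\partial_tu(t)\|_{H^k(\Omega)}\le C\ep .
\]
If, in addition, the data belong to $C^\infty(\overline\Omega)$ and every $u_j$ satisfies the boundary condition, then $u\in C^\infty([-\ep^{-r},\ep^{-r}]\times\overline\Omega)$.
\end{cor}

The spaces $H^k(\Omega)$ cannot be replaced by the spectral spaces used in \cite{BBGI}, even for data supported away from the boundary.

\begin{thm}\label{thm_counter}
In Corollary~\ref{cor}, let $A=A_D$, $f=y^2$ and $(u_0,u_1)=(\ep v_0,0)$ with $0\ne v_0\in C_0^\infty(\Omega)$. If $0\le s<9/2$, then $\|u(t)\|_{H^s_2(A_D)}\le C\ep$ for small $\ep$ and $|t|\le\ep^{-r}$. However, there is $t_0>0$ such that $u(t_0)\notin H^{9/2}_2(A_D)$ for all small $\ep>0$.
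\end{thm}

\noindent
{\bf Remark.}
As in \cite{BFG,BBGI}, more derivatives are assumed than are estimated. On closed manifolds, Theorem~\ref{thm_main} allows $A$ and $f$ to have merely measurable coefficients, and it reduces the exceptional set from measure zero to dimension zero. It does not decide whether a prescribed mass, such as $m=0$, is exceptional.

\medskip

Let us describe the proof. We switch the nonlinearity off slowly outside $[0,T]$, so that the Fourier transform in $t$ can be used. We call an eigenfrequency low or high according to whether it lies below or above a threshold of size $\ep^{-\eta}$, with $\eta$ small. Sums of low frequencies, sums containing one positive high frequency, and sums containing one negative high frequency form three disjoint sets. Multiplication by a function with spectrum in the first set preserves each of the three classes. This is analogous to the rule behind the higher order estimates in \cite{Iw}, that multiplication by an even function preserves parity. As a result, the part of $u$ in the second class almost solves a linear equation with a real potential. The charge of that equation is conserved, and it is coercive on positive frequencies. Hence this part of $u$ stays extremely small.

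Several ingredients come from earlier work. The splitting at $\ep^{-\eta}$, and the plan of combining an almost conserved weak norm of the high modes with polynomial growth of stronger norms, are due to \cite{BFG,BBGI}. Lemma~\ref{lem_NR} refines the small divisor estimates of \cite{DS,BBGI}. The decomposition by time frequencies and the invariants in section~4 are close in spirit to the modulated Fourier expansions of Cohen, Hairer and Lubich~\cite{CHL}. Differentiating in time under compatibility conditions is classical in the local theory of mixed problems (see \cite{RM}), and slow switching is a standard device in perturbation theory. What is new is that the long time analysis is carried out entirely in the variable $t$, so that it needs no estimate for products of eigenfunctions beyond \eqref{H}.

Section~2 collects the linear estimates, the Leibniz rule in time and the small divisor estimate. The solution is constructed in section~3. In section~4 we complete the proofs of Theorem~\ref{thm_main} and Corollary~\ref{cor}. Theorem~\ref{thm_counter} is proved in section~5, and the set $\mathcal M$ is constructed in section~6.

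\vskip3mm
\noindent
{\bf Notations.}
We put
\[
L:=A+m,\quad \Lambda:=L^{1/2},\quad \omega_j:=(\lambda_j+m)^{1/2},\quad \Box:=\partial_t^2+L,
\]
and $\langle g_1,g_2\rangle:=\int_\Omega g_1\overline{g_2}$. We omit the variable $x$ in $f$ and write $f'=\partial_yf$. For a function on $\R\times\Omega$, we write
\[
\|g\|_p:=\sup_{t\in\R}\|g(t)\|_{L^p(\Omega)} .
\]
We fix smooth functions $\psi,\chi_0:\R\to[0,1]$. The function $\psi$ is even, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The function $\chi_0$ equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$.

A free wave is a real solution of $\Box v=0$. It has the form
\[
v=\sum_j\big(e^{\ii\omega_jt}c_j+e^{-\ii\omega_jt}\overline{c_j}\big),\qquad Ac_j=\lambda_jc_j,
\]
and we put $[v]_a^2:=\sum_j\omega_j^{2a}\|c_j\|_{L^2}^2$. The energies of a function $v$ are
\[
E_j(v,t):=\big(\|\partial_t^{j+1}v(t)\|_{L^2}^2+\|\Lambda\partial_t^jv(t)\|_{L^2}^2\big)^{1/2}.
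\]
For a free wave, $E_j(v,t)=2[v]_{j+1}$.

\section{Preliminary}

The assumption \eqref{H} is used only through the next lemma. Throughout, $m>-\lambda_1$.

\begin{lem}\label{lem_GN}
{\rm (i)} The operator $A$ has compact resolvent, and $\#\{j\,|\,\lambda_j\le\lambda\}\le C\lambda^{n/2}$ for $\lambda\ge1$.

\noindent
{\rm (ii)} Let $2\le p\le q\le\infty$, $1/p-1/q\le1/n$ and $\theta:=2/(n+2)$. Then for $g\in\cD(L)$
\begin{equation}\label{GN}
\|g\|_{L^q}\le C\|g\|_{L^2}^\theta\|Lg\|_{L^p}^{1-\theta}\le C\|Lg\|_{L^p}.
\end{equation}
In particular, $L^{-1}:L^\infty\to L^\infty$ and $L^{-n}:L^2\to L^\infty$ are bounded.
\end{lem}

\begin{pf}
For a finite orthonormal family $\{e_i\}$, the second bound in \eqref{H} gives $\sum_i|e^{-tA}e_i(x)|^2\le Ct^{-n/2}$ almost everywhere. By integration, the squared Hilbert--Schmidt norm of $e^{-tA}$ is at most $Ct^{-n/2}$. Taking $t=1/\lambda$ proves (i).

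The Riesz--Thorin theorem gives $\|e^{-tL}\|_{L^p\to L^q}\le Ct^{-\frac n2(\frac1p-\frac1q)}$ for $t\le1$. Hence the identity $g=e^{-tL}g+\int_0^te^{-t'L}Lg\,dt'$ yields
\[
\|g\|_{L^q}\le Ct^{-\frac n4}\|g\|_{L^2}+Ct^{\frac12}\|Lg\|_{L^p},\qquad0<t\le1 .
\]
Since $\|g\|_{L^2}\le C_0\|Lg\|_{L^p}$, we may take $t=\big(\|g\|_{L^2}/(C_0\|Lg\|_{L^p})\big)^{4/(n+2)}$. This proves (ii).
\end{pf}

Let $k\ge n+2$. We define exponents $p_0\ge p_1\ge\cdots$ by
\[
\frac1{p_j}:=0\ \ (j\le k),\qquad
\frac1{p_j}:=\frac{j-k}{2n}\ \ (k\le j\le k+n),\qquad
\frac1{p_j}:=\frac12\ \ (j\ge k+n).
\]
Let $X^k(I)$ be the Banach space of real functions in $\bigcap_{j\le2k}C_b^j(I;L^{p_j})$, where the subscript $b$ means that all the derivatives in question are bounded. We put
\[
\|u\|_{X^k}:=\sup_{t\in I}\sum_{j\le2k}\|\partial_t^ju(t)\|_{L^{p_j}},\qquad
|u(t)|_k:=\sum_{j\le k}\|\partial_t^ju(t)\|_{L^\infty}.
\]
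In these spaces the Leibniz rule holds with no upper bound on $k$.

\begin{lem}\label{lem_Leib}
Let $\chi=\chi(t)$ belong to a bounded subset of $C_b^{2k+1}(\R)$. Then $u\mapsto\chi f(u)$ is continuous on $X^k(I)$. If $|u(t)|_k\le1$, $j\le2k$ and $2\le p\le p_j$, then
\begin{equation}\label{Leib}
\|\partial_t^j(\chi f(u))(t)\|_{L^p}\le C|u(t)|_k\sum_{i\le j}\|\partial_t^iu(t)\|_{L^p}.
\end{equation}
For $u,v$ in the unit ball of $X^k(I)$,
\[
\|\chi f(u)-\chi f(v)\|_{X^k}\le C(\|u\|_{X^k}+\|v\|_{X^k})\|u-v\|_{X^k}.
\]
If $u\in X^k(I)\cap C^{2k+1}(I;L^2)$, then $f(u)\in C^{2k+1}(I;L^2)$.
\end{lem}

\begin{pf}
The derivative $\partial_t^jf(u)$ is a linear combination of the terms
\[
f^{(a)}(u)\,\partial_t^{i_1}u\cdots\partial_t^{i_a}u,\qquad i_1+\dots+i_a=j,\quad i_1,\dots,i_a\ge1 .
\]
When $j\le2k+1$, at most one of the orders exceeds $k$. We estimate a factor of highest order in $L^p$ and the others in $L^\infty$. For $a=0,1$ we also use $|f(y)|\le Cy^2$ and $|f'(y)|\le C|y|$. The same H\"older estimates justify each differentiation. Applied to differences, one factor at a time, they give the continuity and the Lipschitz bound.
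\end{pf}

\begin{lem}\label{lem_lin}
{\rm (i)} Let $i\ge1$, $F\in C^{i-1}(I;L^2)$ and $t_0\in I$. Let $v_0,\dots,v_i\in L^2$ satisfy $v_{i-1}\in\cD(\Lambda)$ and
\[
v_j\in\cD(L),\quad v_{j+2}=-Lv_j+\partial_t^jF(t_0)\qquad(j\le i-2).
\]
Then the solution of $\Box v=F$ with data $(v_0,v_1)$ at $t_0$ belongs to $C^i(I;L^2)\cap C^{i-1}(I;\cD(\Lambda))$. It satisfies $\partial_t^jv(t_0)=v_j$ for $j\le i$, and
\begin{equation}\label{energy}
|E_j(v,t_2)-E_j(v,t_1)|\le\int_{t_1}^{t_2}\|\partial_t^jF(t)\|_{L^2}\,dt\qquad(j\le i-1,\ t_1<t_2).
\end{equation}

\noindent
{\rm (ii)} If $v\in C_b^{2k}(I;L^2)$ is real and $\Box v=F\in X^k(I)$, then $v\in X^k(I)$. For $i=2k-1$ and $i=2k$,
\begin{equation}\label{ell}
\sum_{j\le i}\|\partial_t^jv(t)\|_{L^{p_j}}\le
C\sum_{j\le i}\|\partial_t^jv(t)\|_{L^2}+C\sum_{j\le i-2}\|\partial_t^jF(t)\|_{L^{p_j}} .
\end{equation}
The last sum can be omitted if $F=\chi f(v)$, with $\chi$ as in Lemma~\ref{lem_Leib}, and $|v(t)|_k$ is sufficiently small.
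\end{lem}

\begin{pf}
For $i=1$, (i) is the usual energy inequality. For $i\ge2$, apply the case $i-1$ to $\partial_tF$ and $v_1,\dots,v_i$, and call the solution $w$. Then $v=v_0+\int_{t_0}^tw$ solves the original problem.

For (ii), we use the identity
\begin{equation}\label{ladder}
L\partial_t^jv=\partial_t^jF-\partial_t^{j+2}v
\end{equation}
together with \eqref{GN} for $(p,q)=(p_{j+2},p_j)$, successively for $j=k+n-1,\dots,0$. Here $j+2\le2k-1$, and $p_j=2$ for $j\ge k+n$. The last assertion follows from \eqref{Leib} by absorption.
\end{pf}

We turn to small divisors. By Lemma~\ref{lem_GN} (i), we can fix numbers $\mu_i$, independent of $m$, such that
\begin{equation}\label{cuts}
4^i\le\mu_i\le2\cdot4^i,\qquad \inf_j|\mu_i-\lambda_j|\ge c_02^{-ni},\qquad i=0,1,2,\dots
\end{equation}
Consider a formal sum $\varsigma_1\omega_{j_1}+\dots+\varsigma_l\omega_{j_l}$ with signs $\varsigma_a=\pm1$. Its \emph{index at $\mu_i$} is the sum of those $\varsigma_a$ for which $\lambda_{j_a}>\mu_i$. The following lemma is proved in section~6.

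\begin{lem}\label{lem_NR}
There is a set $\mathcal M$ of Hausdorff dimension zero with the following property. For $m\in(-\lambda_1,\infty)\setminus\mathcal M$ and $Q\in\mathbb N$, there exist $c,\gamma>0$ such that for all $H\in\mathbb N$
\[
|\varsigma_1\omega_{j_1}+\dots+\varsigma_l\omega_{j_l}|\ge c2^{-\gamma H},
\]
provided that $l\le Q$, that $\lambda_{j_a}\le4^H$ for all $a$, and that the index at $\mu_i$ is non-zero for some $i\le H$.
\end{lem}

Finally we recall some facts about multipliers in $t$. For $g\in C_b(\R;L^p)$, let $\spec g$ be the support of its Fourier transform in $t$. Let $\varphi$ be a smooth compactly supported function whose values are scalars or bounded operators on $L^p$. The multiplier $\varphi(D_t)$, where $D_t=-\ii\partial_t$, is the convolution with a kernel of $L^1$ norm at most
\begin{equation}\label{kernel}
C\big(\|\varphi\|_{L^1(\R)}+\|\varphi''\|_{L^1(\R)}\big).
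\end{equation}
We have
\begin{equation}\label{spec}
\spec(\varphi(D_t)g)\subset{\rm supp}\,\varphi\cap\spec g,\qquad
\spec(g_1g_2)\subset\spec g_1+\spec g_2,
\end{equation}
where $g_1\in C_b(\R;L^\infty)$ and $g_2\in C_b(\R;L^p)$ have compact spectra.

\section{Proof of the existence in Theorem~\ref{thm_main}}

Uniqueness follows from \eqref{energy} with $j=0$ and Gronwall's inequality, since solutions are locally bounded. The same is true when $f$ is multiplied by a bounded function of $t$. By time reversal, it suffices to consider $t\ge0$.

We may assume $k\ge n+2$. Put
\[
\rho:=2k(2kr+1),\quad R:=\rho+r+1,\quad d:=3R+6,\quad D:=(d+1)^{d+2},
\]
\[
\ell:=\ep^{-1/4},\qquad\Theta:=\ep^{-1/20}.
\]
For $0\le T\le\ep^{-r}$, let
\[
\chi(t):=\chi_0(t/\ell)\,\chi_0((T-t)/\ell).
\]
This function equals $1$ on $[0,T]$ and is supported in $J:=[-\ell,T+\ell]$. From now on $\ep$ is sufficiently small. Constants may depend on $A,m,f,r,k$, but not on $\ep$, $T$ or the data.

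\vskip3mm
\noindent
{\bf Decomposition in time frequency.}
Let $\eta>0$ be a small number, to be fixed in Lemma~\ref{lem_mult}. Choose $h\in\mathbb N$ such that $N:=2^h\in[\ep^{-\eta},2\ep^{-\eta})$, and put $M:=4(D+1)N$. We call $\omega_j$ \emph{low} if $\lambda_j<\mu_h$, and \emph{high} otherwise. Lemma~\ref{lem_NR} with $Q=2D+3$ gives $\delta=cN^{-\gamma}\le1$, with $c,\gamma$ independent of $\eta$, such that
\begin{equation}\label{NR}
|\varsigma_1\omega_{j_1}+\dots+\varsigma_l\omega_{j_l}|\ge(2D+5)\delta
\end{equation}
whenever $l\le2D+3$, all $\omega_{j_a}\le M$, and the index at one of $\mu_0,\dots,\mu_h$ is non-zero. Define
\begin{gather*}
\Gamma_0:=\{0\}\cup\{\pm\omega_j\,|\,\omega_j\text{ low}\},\qquad
\Gamma_+:=\{\omega_j\,|\,\omega_j\text{ high}\}\cup[M,\infty),\\
\Gamma_-:=-\Gamma_+,\qquad B:=\Gamma_0+[-\delta,\delta],\qquad S:=\Gamma_++[-\delta,\delta].
\end{gather*}
Let $B_a:=B+\dots+B$, with $a$ terms. These sets are symmetric and increase with $a$. Moreover $B\subset[-3N,3N]$ and $S\subset[1,\infty)$. We claim that
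\begin{equation}\label{sep}
0\notin S+B_{D+1},\qquad0\notin S+S+B_{D+1}.
\end{equation}
Indeed, if a summand from $S$ is at least $M-\delta$, then the total is positive. Otherwise the total lies within $(D+3)\delta$ of a sum of at most $D+3$ terms $\pm\omega_j$ with $\omega_j\le M$. This sum has index $1$ or $2$ at $\mu_h$, so \eqref{NR} applies.

For a closed set $\Gamma\subset\R$, let $\varphi_\Gamma$ be the characteristic function of its $2\delta/3$-neighborhood, convolved with an even mollifier of radius $\delta/3$. Then $\varphi_\Gamma$ equals $1$ on the $\delta/3$-neighborhood of $\Gamma$, is supported in $\Gamma+[-\delta,\delta]$, and satisfies $|\varphi_\Gamma^{(i)}|\le C_i\delta^{-i}$. By \eqref{sep}, the even function
\[
\zeta:=1-\varphi_{\Gamma_0}-\varphi_{\Gamma_+}-\varphi_{\Gamma_-}
\]
is supported in $[-M,M]$ and vanishes within $\delta/3$ of every $\pm\omega_j$.

Choose $K\in[\ep^{-R},2\ep^{-R})$ such that $K/M$ is a power of two. Let $P_0$, $P_\pm$ and $G$ be the multipliers with symbols
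\[
\varphi_{\Gamma_0}(\tau),\qquad\varphi_{\Gamma_\pm}(\tau)\psi(\tau/K),\qquad\zeta(\tau)(L-\tau^2)^{-1},
\]
respectively, and let $P_\infty:=1-\psi(D_t/K)$. The operators $P_0$, $P_\infty$ and $G$ preserve real functions, and $P_-g=\overline{P_+g}$ for real $g$. The operator $G$ maps $C_b(\R;L^2)$ into $C_b^2(\R;\cD(L))$, and
\begin{equation}\label{identity}
1=P_0+P_++P_-+P_\infty+\Box G .
\end{equation}
All these operators commute with $\Box$ on $C_b^2(\R;L^2)\cap C_b(\R;\cD(L))$.

\begin{lem}\label{lem_mult}
One can fix $\eta>0$ so that, for small $\ep$, we have $M^{4k}\le\Theta$, $\delta^{-1}\le\Theta$, and the following.
\begin{enumerate}
\item[(i)] For $p=2,\infty$, the operators $P_0,P_\pm,G,\partial_tG$ have norm at most $\Theta$ on $C_b(\R;L^p)$. So does $\Lambda G$ for $p=2$.
\item[(ii)] $\|P_\infty g\|_p\le C\ep^R\|\partial_tg\|_p$ for $p=2,\infty$.
\item[(iii)] The kernel of $P_+$ has $L^1$ norm at most $\ep^R$ on $\{|t|\ge\ell\}$.
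\item[(iv)] The function $\chi_*:=\psi(2D_t/\delta)\chi$ has spectrum in $[-\delta,\delta]$, and $\|\chi-\chi_*\|_{L^p(\R)}\le\ep^{R+2}$ for $p=1,\infty$.
\item[(v)] If $b\in C_b^2(\R;L^2)\cap C_b(\R;\cD(L))$ has compact spectrum in $[1,\infty)$, then $\|(\partial_t-\ii\Lambda)b\|_2\le C\|\Box b\|_2$.
\end{enumerate}
\end{lem}

\begin{pf}
On the support of $\zeta$, the operators $(L-\tau^2)^{-1}$ and $\Lambda(L-\tau^2)^{-1}$ have norm at most $C/\delta$ on $L^2$. By Lemma~\ref{lem_GN} and the identity
\[
(L-\tau^2)^{-1}=\sum_{i<n}\tau^{2i}L^{-i-1}+\tau^{2n}L^{-n}(L-\tau^2)^{-1},
\]
the resolvent has norm at most $CM^{2n}/\delta$ on $L^\infty$. Its derivatives in $\tau$ are polynomials in $\tau$ and the resolvent. Hence \eqref{kernel} bounds the norms of $P_0$, $G$, $\partial_tG$ and $\Lambda G$ by $CN^{C_1}$, where $C_1$ depends only on $n$ and $\gamma$.

The symbol of $P_+$ is the sum of $\varphi_{\Gamma_+}(\tau)\psi(\tau/M)$ and of $\log_2(K/M)$ dilates of
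\[
\phi(\tau):={\bf 1}_{\tau>0}\big(\psi(\tau)-\psi(2\tau)\big).
\]
So $P_\pm$ has norm at most $CN^{C_1}+C|\log\ep|$. We fix $\eta$ with $\eta\max(C_1,\gamma,4k)<1/20$. This gives the bounds on $M$ and $\delta$, and (i). Assertion (ii) follows from the mean value theorem.

For $i\ge2$, the $i$-th derivative of the symbol of $P_+$ has $L^1$ norm at most $C_iM\delta^{-i}$. Thus the quantity in (iii) is at most $C_iM\ell(\delta\ell)^{-i}$. The kernel of $\psi(D_t)$ has integral one and vanishing higher moments, so the quantity in (iv) is at most
\[
C_i\delta^{-i}\|\chi^{(i)}\|_{L^p(\R)}\le C_i\ell(\delta\ell)^{-i}.
\]
Since $\delta\ell\ge\ep^{-1/5}$, we obtain (iii) and (iv) by taking $i$ large.

For (v), the symbols satisfy $\ii(\tau-\Lambda)=-\ii(\tau+\Lambda)^{-1}(L-\tau^2)$ for $\tau>0$. By rescaling and \eqref{kernel}, the multiplier with symbol $\phi(2^{-i}\tau)(\tau+\Lambda)^{-1}$ has norm at most $C2^{-i}$ on $C_b(\R;L^2)$. We sum over $i\ge-1$.
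\end{pf}

Fix an integer $k_1\ge k$ with $\eta(2k_1-1)\ge R$, and put $\sigma:=2k_1+1$. The next lemma turns compatible data into a free wave which is regular in the spectral sense.

\begin{lem}\label{lem_in}
The equation $\Box u=\chi f(u)$ has a solution on $[-\ell,0]$ with data $(u_0,u_1)$ at $t=0$. The free wave $\uin$ with the same Cauchy data at $t=-\ell$ satisfies
\begin{equation}\label{in}
[\uin]_{2k_1}\le C\ep,\qquad\|\uin\|_{X^k(\R)}\le C\ep,\qquad\|\Lambda P_+\uin\|_2\le C\ep^{R+1}.
\end{equation}
\end{lem}

\begin{pf}
Consider the closed set of all $u\in X^{k_1}([-\ell,0])$ such that $\|u\|_{X^{k_1}}\le C_0\ep$ and $\partial_t^ju(0)=u_j$ for $j\le2k_1$. For large $C_0$ it contains $\psi(t)\sum_{j\le2k_1}t^ju_j/j!$. Map $u$ to the solution $v$ of $\Box v=\chi f(u)$ with data $(u_0,u_1)$.

The recursion for $u_j$ gives $\|Lu_j\|_{L^2}\le C\ep$ for $j\le2k_1-1$, and $\chi-1$ vanishes to infinite order at $0$. So Lemmas~\ref{lem_Leib} and~\ref{lem_lin} give $\partial_t^jv(0)=u_j$ for $j\le2k_1$, and
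\[
\|v\|_{X^{k_1}}\le C\ep+C\ell(C_0\ep)^2 .
\]
In the same way, the map has Lipschitz constant at most $CC_0\ell\ep$. It therefore has a fixed point $u$.

Since $\chi$ vanishes to infinite order at $-\ell$, the time derivatives of $u$ and $\uin$ agree there. This gives the first bound in \eqref{in}, and Lemma~\ref{lem_lin} (ii) gives the second. The symbol of $P_+$ vanishes at every $-\omega_j$ and at every low $\omega_j$. Hence
\[
\|\Lambda P_+\uin\|_2\le CN^{1-2k_1}[\uin]_{2k_1}\le C\ep^{R+1}.
\]
\end{pf}

The main step is the following a priori estimate.

\begin{prop}\label{prop}
Let $0\le\alpha\le1$. Suppose that $u\in X^k(\R)$ solves $\Box u=\alpha\chi f(u)$, equals $\uin$ for $t\le-\ell$, and satisfies
\begin{equation}\label{boot}
\sup_t|u(t)|_k\le\ep^{1/2},\qquad\|P_+u\|_2\le\ep^\rho .
\end{equation}
Then, with $C$ independent of $\alpha$,
\begin{gather}
\|u\|_{X^k}\le C\ep^{-2kr},\label{c1}\\
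\|P_+u\|_2\le C\ep^{\rho+1},\label{c2}\\
\sup_t|u(t)|_k+\sum_{j\le2k-1}\|\partial_t^ju\|_2\le C\Theta\ep .\label{c3}
\end{gather}
\end{prop}

\begin{pf}
We write $\cN(y):=\alpha\chi f(y)$. Let $\uout$ be the free wave which equals $u$ for $t\ge T+\ell$.

Step 1. We prove \eqref{c1}. With $\Phi(y):=\int_0^yf$, we have
\[
\frac d{dt}\Big(E_0(u,t)^2-2\alpha\chi\int_\Omega\Phi(u)\Big)=-2\alpha\chi'\int_\Omega\Phi(u).
\]
Here $|\int_\Omega\Phi(u)|\le C\ep^{1/2}E_0(u,t)^2$ and $\|\chi'\|_{L^1(\R)}\le C$. It follows that
\begin{equation}\label{E0}
\sup_tE_0(u,t)\le C\ep .
\end{equation}
Since $|J|\le3\ep^{-r}$, the estimates \eqref{energy} and \eqref{Leib} give, for $1\le j\le2k-1$,
\[
\sup_tE_j(u,t)\le C\ep+C\ep^{-r}\sum_{i\le j}\|\partial_t^iu\|_2
\le C\ep+C\ep^{-r}\sum_{i<j}\sup_tE_i(u,t).
\]
By induction $E_j(u,t)\le C\ep^{1-jr}$, and \eqref{c1} follows from Lemma~\ref{lem_lin} (ii).

Step 2. We construct the part of $u$ generated by the low frequencies, and the part which is linear in the high ones. Put
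\[
b:=P_+u,\qquad Y:=\|b\|_2\le\ep^\rho .
\]
Let $\mathcal B$ be the closed ball of radius $2\Theta\ep^{1/2}$ about $0$ in the real space $C_b(\R;L^\infty)$. On $\mathcal B$, the map $U\mapsto G\cN(U)$ has Lipschitz constant at most $C\Theta^2\ep^{1/2}\le\ep^{1/3}$, both for $\|\cdot\|_\infty$ and for $\|\cdot\|_2$. Since $\|P_0u\|_\infty\le\Theta\ep^{1/2}$, there is $U\in\mathcal B$ with
\[
U=P_0u+G\cN(U).
\]
The potential $V:=\cN'(U)$ is real, and $\Theta\|V\|_\infty\le\ep^{1/3}$. So a Neumann series gives $w\in C_b(\R;L^2)$ with
\begin{equation}\label{w}
w=b+G(Vw),\qquad\|w\|_2\le2Y .
\end{equation}
We claim that
\begin{equation}\label{small}
\|P_+\cN(U)\|_2+\|P_+(V\overline w)\|_2+\|(P_0+P_-+P_\infty)(Vw)\|_2\le C\ep^R .
\end{equation}

Let $f_*$ be the Taylor polynomial of $f$ of degree $d$ at $y=0$, and let $\cN_*:=\alpha\chi_*f_*$. For $|y|\le\ep^{1/3}$ we have
\[
|\cN(y)-\cN_*(y)|+|\cN'(y)-\cN_*'(y)|\le C\ep^{R+2}.
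\]
Define $U^0:=0$ and $U^{i+1}:=P_0u+G\cN_*(U^i)$. These functions stay in $\mathcal B$, and
\[
\|U^{i+1}-U\|_\infty\le\ep^{1/3}\|U^i-U\|_\infty+C\Theta\ep^{R+2}.
\]
Put $U_*:=U^d$, $V_*:=\cN_*'(U_*)$ and $w_*:=\sum_{i=0}^d(GV_*)^ib$. Since $d/3=R+2$, we get
\begin{equation}\label{approx}
\|U-U_*\|_\infty+\|\cN(U)-\cN_*(U_*)\|_\infty+\|V-V_*\|_\infty+\|w-w_*\|_2\le C\Theta^2\ep^{R+2}.
\end{equation}
Both $P_0u$ and $\chi_*$ have spectrum in $B$, and $b$ has compact spectrum in $S$. Hence \eqref{spec} gives
\begin{equation}\label{spU}
\spec U_*\subset B_{(d+1)^d},
\end{equation}
and then
\[
\spec\cN_*(U_*)\subset B_D,\qquad\spec(V_*w_*)\subset S+B_D,\qquad\spec(V_*\overline{w_*})\subset-S+B_D .
\]
By \eqref{sep}, it follows that
\[
P_+\cN_*(U_*)=0,\qquad P_+(V_*\overline{w_*})=0,\qquad(P_0+P_-)(V_*w_*)=0 .
\]
Together with \eqref{approx}, this bounds all the terms in \eqref{small} except $P_\infty(Vw)$. For that term, the equations for $U$ and $w$ and Lemma~\ref{lem_mult} (i) give $\|\partial_tU\|_\infty+\|\partial_tw\|_2\le C$. Thus $\|\partial_t(Vw)\|_2\le C$, and Lemma~\ref{lem_mult} (ii) completes the proof of \eqref{small}.

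Step 3. We show that $w$ almost solves a linear equation. Let $v:=u-U$. By \eqref{identity},
\[
v=b+\overline b+P_\infty u+G\big(\cN(u)-\cN(U)\big).
\]
Since $u\in\mathcal B$, we obtain
\begin{equation}\label{v}
\|v\|_p\le C(\|b\|_p+\ep^R),\qquad p=2,\infty .
\end{equation}
We have $\|Lb\|_\infty\le\Theta\|\cN(u)-\partial_t^2u\|_\infty\le1$. So \eqref{GN} with $p=q=\infty$ gives $\|b\|_\infty\le C\ep^{\rho\theta}$. As $\rho\theta\ge r+2$, we find $\|v\|_\infty\le C\ep^{r+2}$. Therefore
\[
\cN(u)=\cN(U)+Vv+W,\qquad\|W\|_2\le C\|v\|_\infty\|v\|_2\le C\ep^{r+2}(Y+\ep^R).
\]
Put
\[
\cE:=\ep^R+\ep^{r+1}Y .
\]
Then $\Theta\|W\|_2\le C\cE$. The function $z:=v-w-\overline w$ satisfies $z=P_\infty u+G(Vz+W)$, so $\|z\|_2\le C\cE$. Now
\[
\Box b=P_+\cN(u)=P_+\big(\cN(U)+Vw+V\overline w+Vz+W\big),
\]
and \eqref{small} implies
\begin{equation}\label{boxb}
\|\Box b-P_+(Vw)\|_2\le C\cE .
\end{equation}
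By \eqref{w} and \eqref{identity},
\[
\Box w=\Box b+(1-P_+)(Vw)-(P_0+P_-+P_\infty)(Vw).
\]
Using \eqref{small} again, we arrive at
\begin{equation}\label{boxw}
\|\Box w-Vw\|_2\le C\cE .
\end{equation}

Step 4. We prove \eqref{c2}. The function $w$ belongs to $C_b^2(\R;L^2)\cap C_b(\R;\cD(L))$, and we consider its charge
\[
\mathcal Q(t):={\rm Im}\,\langle\partial_tw(t),w(t)\rangle .
\]
Since $L$ is symmetric and $V$ is real, \eqref{boxw} gives
\begin{equation}\label{Q1}
|\mathcal Q'(t)|=|{\rm Im}\,\langle\Box w-Vw,w\rangle|\le C\cE Y .
\end{equation}
By \eqref{w} and Lemma~\ref{lem_mult} (i),
\begin{equation}\label{Q2}
\|\partial_t(w-b)\|_2+\|\Lambda(w-b)\|_2\le C\ep^{1/3}Y .
\end{equation}
By \eqref{boxb}, $\|\Box b\|_2\le C(\ep^{1/3}Y+\cE)$. Lemma~\ref{lem_mult} (v) and \eqref{Q2} give the same bound for $\|(\partial_t-\ii\Lambda)w\|_2$. Hence
\begin{equation}\label{Q3}
\big|\mathcal Q(t)-\|\Lambda^{1/2}w(t)\|_{L^2}^2\big|\le C(\ep^{1/3}Y+\cE)Y .
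\end{equation}
We integrate \eqref{Q1} from $-2\ell$, and use \eqref{Q2}, \eqref{Q3} and $\Lambda\ge\omega_1>0$. For $-2\ell\le t\le T+2\ell$, this yields
\begin{equation}\label{Q4}
\|b(t)\|_{L^2}^2\le C\|\Lambda b(-2\ell)\|_{L^2}^2+C\ep^{1/3}Y^2+C\ep^{-r}\cE Y .
\end{equation}

It remains to treat the other times. For $t\le-2\ell$, Lemma~\ref{lem_mult} (iii) and \eqref{E0} give $\|\Lambda(b-P_+\uin)(t)\|_{L^2}\le\ep^R$. So $\|\Lambda b(t)\|_{L^2}\le C\ep^R$ there, by \eqref{in}. Likewise $\|(b-P_+\uout)(t)\|_{L^2}\le\ep^R$ for $t\ge T+2\ell$. The norm $\|P_+\uout(t)\|_{L^2}$ does not depend on $t$. Hence
\begin{equation}\label{out}
\|P_+\uout\|_2\le Y+\ep^R,
\end{equation}
and $\|b(t)\|_{L^2}\le\|b(T+2\ell)\|_{L^2}+2\ep^R$ for $t\ge T+2\ell$. Together with \eqref{Q4}, these bounds give
\[
Y^2\le C\ep^{2R}+C\ep^{1/3}Y^2+C\ep^{R-r}Y .
\]
Thus $Y\le C\ep^{R-r}$, which is \eqref{c2}.

Step 5. We prove \eqref{c3}. By \eqref{approx} and \eqref{v},
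\begin{equation}\label{uU}
\|u-U_*\|_2\le C\ep^\rho .
\end{equation}
Write $u=u^\flat+u^\sharp$, where $u^\flat:=\psi(D_t/M)u$. By \eqref{E0}, $\|\partial_t^ju^\flat\|_2\le CM^j\ep\le C\Theta\ep$ for $j\le2k$. By \eqref{spU}, $\psi(D_t/M)U_*=U_*$. Hence $\|u^\sharp\|_2\le C\ep^\rho$, while $\|\partial_t^{2k}u^\sharp\|_2\le C\ep^{-2kr}$ by \eqref{c1}. We apply the Landau--Kolmogorov inequality to the scalar functions $\langle u^\sharp(t),g\rangle$ with $\|g\|_{L^2}=1$. For $j\le2k-1$, it gives
\[
\|\partial_t^ju^\sharp\|_2\le C\|u^\sharp\|_2^{1-\frac j{2k}}\|\partial_t^{2k}u^\sharp\|_2^{\frac j{2k}}
\le C\ep^{\frac\rho{2k}-2kr}=C\ep .
\]
Now \eqref{c3} follows from Lemma~\ref{lem_lin} (ii) with $i=2k-1$.
\end{pf}

\noindent
{\bf Proof of Theorem~\ref{thm_main} (i).}
We use the Leray--Schauder theorem~\cite{LS} in the following form. Let $O$ be a bounded open neighborhood of $0$ in a Banach space, and let $\mathcal K$ be a continuous map from $\overline O$ into that space with relatively compact range. If $F\ne\alpha\mathcal K(F)$ for all $F\in\partial O$ and $\alpha\in[0,1]$, then $\mathcal K$ has a fixed point in $O$.

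Let $X_J$ be the space of all $F\in X^k(\R)$ supported in $J$. Let $\mathcal RF$ be the solution of $\Box v=F$ which vanishes for $t\le-\ell$. By Lemma~\ref{lem_lin}, $\mathcal R$ is bounded from $X_J$ to $X^k(\R)$, and also to $C^{2k+1}(J;L^2)\cap C^{2k}(J;\cD(\Lambda))$.

We check that $\mathcal R:X_J\to X^k(J)$ is compact. The embedding $\cD(\Lambda)\subset L^2$ is compact. By the Arzel\`a--Ascoli theorem, the image of a bounded sequence therefore has a subsequence which is Cauchy in $C^{2k}(J;L^2)$. By \eqref{ladder}, $L\partial_t^j\mathcal RF$ is bounded in $L^{p_{j+2}}$ along this subsequence for $j\le2k-2$. The first inequality in \eqref{GN} then shows that the subsequence is Cauchy in $X^k(J)$.

Put $u_F:=\uin+\mathcal RF$ and $\mathcal K(F):=\chi f(u_F)$. By Lemma~\ref{lem_Leib}, $\mathcal K$ is continuous on $X_J$ and maps bounded sets to relatively compact sets. Let
\[
O:=\Big\{F\in X_J\ \Big|\ \|F\|_{X^k}<\ep^{-2kr-1},\ \ \sup_t|u_F(t)|_k<\ep^{1/2},\ \ \|P_+u_F\|_2<\ep^\rho\Big\}.
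\]
This set is bounded and open, and it contains $0$ by \eqref{in}. Suppose that $F\in\overline O$ and $F=\alpha\mathcal K(F)$. Then Proposition~\ref{prop} applies to $u_F$, and its conclusions together with \eqref{Leib} show that $F\in O$. Hence $\mathcal K$ has a fixed point $F\in O$.

By uniqueness, $u=u_F$ coincides on $[-\ell,0]$ with the solution in Lemma~\ref{lem_in}. It therefore solves \eqref{KG} on $[0,T]$. We take $T=\ep^{-r}$.
\hfill$\Box$

\section{Proof of the estimates in Theorem~\ref{thm_main} and Corollary~\ref{cor}}

To obtain (ii), we must remove the factor $\Theta$ from \eqref{c3}. Let $T\in[0,\ep^{-r}]$ be arbitrary, and let $u$ be the solution of $\Box u=\chi f(u)$ constructed above. We keep the notation of Proposition~\ref{prop}, with $\alpha=1$. For a free wave $v$ and $0\le i<h$, put
\[
I_i(v):=\sum_{\mu_i<\lambda_j<\mu_h}\omega_j\|c_j\|_{L^2}^2 .
\]

\begin{lem}\label{lem_action}
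We have $|I_i(\uout)-I_i(\uin)|\le\ep^3$ for $0\le i<h$.
\end{lem}

\begin{pf}
We construct a multiplier which obeys the Leibniz rule on the relevant functions. For $a\le D$ and $c\in\mathbb Z$, consider the sums of at most $a$ terms $\pm\omega_j$, with $\omega_j$ low, whose index at $\mu_i$ is $c$. Let $B_a^c$ be the set of points within $a\delta$ of such a sum. Then
\[
B_a=\bigcup_cB_a^c,\qquad B_a^c+B_{a'}^{c'}\subset B_{a+a'}^{c+c'},\qquad B_a^{-c}=-B_a^c .
\]
By \eqref{NR}, the sets $B_D^c$ are at mutual distance at least $5\delta$. Define
\[
Z:=\sum_{|c|\le D}\ii c\,\varphi_{B_D^c}(D_t).
\]
Its kernel is real and odd, and has $L^1$ norm at most $CM\delta^{-2}\le C\Theta^3$.

A function with spectrum in $B_a$ is a finite sum of functions with spectra in the sets $B_a^c$, and $Z$ multiplies these by $\ii c$. So \eqref{spec} gives
\begin{equation}\label{derivation}
Z(g_1g_2)=(Zg_1)g_2+g_1(Zg_2)
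\end{equation}
whenever $\spec g_1\subset B_a$, $\spec g_2\subset B_{a'}$ and $a+a'\le D$.

The symbol of $Z$ is supported in $B_{D+1}$, so by \eqref{sep} it vanishes at $\pm\omega_j$ for high $\omega_j$. It equals $\pm\ii$ at $\pm\omega_j$ if $\mu_i<\lambda_j<\mu_h$, and it vanishes there if $\lambda_j<\mu_i$. Consequently the quantity
\[
\mathcal W(v,t):=\langle\partial_tv,Zv\rangle-\langle v,Z\partial_tv\rangle
\]
equals $4I_i(v)$ for every free wave $v$ of finite energy. By dominated convergence, $\mathcal W(u,t)$ tends to $4I_i(\uin)$ as $t\to-\infty$, and to $4I_i(\uout)$ as $t\to\infty$. With $F=\chi f(u)$, we have
\[
\partial_t\mathcal W(u,t)=\langle F,Zu\rangle-\langle u,ZF\rangle .
\]
Since $F$ has compact support in $t$ and the kernel of $Z$ is odd, Fubini's theorem gives
\[
2\big(I_i(\uout)-I_i(\uin)\big)=\int_\R\chi\,\langle f(u),Zu\rangle\,dt .
\]
By \eqref{uU}, replacing $f(u)$ by $f_*(U_*)$ and $Zu$ by $ZU_*$ changes this integral by at most $C\Theta^3\ep^{\rho-r}$.

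Let $\Phi_*(y):=\int_0^yf_*$, which is a polynomial of degree at most $d+1$. By \eqref{spU} and \eqref{derivation}, $f_*(U_*)ZU_*=Z(\Phi_*(U_*))$. Hence
\[
\int_\R\chi\,\langle f_*(U_*),ZU_*\rangle\,dt=-\int_\R(Z\chi)(t)\Big(\int_\Omega\Phi_*(U_*)\Big)dt .
\]
Finally $Z\chi_*=0$, because $\spec\chi_*\subset B_D^0$. So Lemma~\ref{lem_mult} (iv) gives $\|Z\chi\|_{L^1(\R)}\le C\Theta^3\ep^{R+2}$. The lemma follows, since $\rho\ge r+4$.
\end{pf}

\noindent
{\bf Proof of Theorem~\ref{thm_main} (ii).}
We first show that
\begin{equation}\label{outbound}
[\uout]_{2k-1}\le C\ep .
\end{equation}
Let $c_j$ be the coefficients of $\uout$. The modes with $\lambda_j<\mu_0$ are controlled by \eqref{E0}. For the other low modes, Lemma~\ref{lem_action} and \eqref{in} give
\begin{align*}
\sum_{\mu_0<\lambda_j<\mu_h}\omega_j^{4k-2}\|c_j\|_{L^2}^2
&\le C\sum_{i<h}2^{(4k-3)i}I_i(\uout)\\
&\le C\sum_{i<h}2^{(4k-3)i}\big(2^{-(4k_1-1)i}\ep^2+\ep^3\big)\le C\ep^2,
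\end{align*}
since $k_1\ge k$ and $N^{4k}\le\Theta$. The symbol of $P_+$ equals $1$ at every high $\omega_j\le K$. So \eqref{out} gives
\[
\sum_{\lambda_j>\mu_h}\|c_j\|_{L^2}^2\le\|P_+\uout\|_2^2+K^{-2}[\uout]_1^2\le C\ep^{2\rho}.
\]
Step 1 of Proposition~\ref{prop} gives $[\uout]_{2k}\le C\ep^{-2kr}$. By H\"older's inequality, the high modes contribute at most $C\ep^{\frac\rho{2k}-2kr}=C\ep$ to $[\uout]_{2k-1}$. This proves \eqref{outbound}.

We now apply \eqref{energy} on $[T,T+\ell]$. By \eqref{Leib} and \eqref{c3},
\[
E_j(u,T)\le2[\uout]_{j+1}+C\ell(\Theta\ep)^2\le C\ep,\qquad j\le2k-2 .
\]
Lemma~\ref{lem_lin} (ii) then gives $|u(T)|_k\le C\ep$. On $[0,T]$, the function $u$ is the unique solution of \eqref{KG}. Since $T\in[0,\ep^{-r}]$ is arbitrary, (ii) follows.
\hfill$\Box$

\vskip3mm
\noindent
{\bf Proof of Theorem~\ref{thm_main} (iii).}
We know that $u\in X^k(I)$. It suffices to show that, for every $k\ge n+2$, this implies $u\in X^{k+1}(I)$. Since $f(u)\in X^k(I)$ and the data are compatible, Lemma~\ref{lem_lin} (i) gives $u\in C^{2k+1}(I;L^2)$. Then $f(u)\in C^{2k+1}(I;L^2)$ by Lemma~\ref{lem_Leib}, and so $u\in C^{2k+2}(I;L^2)$.

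Let $\widetilde p_j$ be the exponents which define $X^{k+1}$. Then $\widetilde p_{j+2}=p_{j+1}\le p_j$, so that $\partial_t^jf(u)\in C(I;L^{\widetilde p_{j+2}})$ for $j\le k+n$. By \eqref{ladder} and \eqref{GN}, we get $\partial_t^ju\in C(I;L^{\widetilde p_j})$ successively for $j=k+n,\dots,0$.
\hfill$\Box$

\vskip3mm
\noindent
{\bf Proof of Corollary~\ref{cor}.}
Take $\sigma$ from Theorem~\ref{thm_main}, applied with $r+1$ and $k':=2k+3$ in place of $r$ and $k$. For $a\ge n$, the space $H^a(\Omega)$ is an algebra contained in $L^\infty$, on which $f$ acts smoothly. So the recursion gives $\|u_j\|_{H^{\sigma+n-j}(\Omega)}\le C\ep$ for $j\le\sigma$, and the data are compatible of order $\sigma$. The theorem, with $C\ep$ in place of $\ep$, yields $\|\partial_t^ju(t)\|_{L^\infty}\le C\ep$ for $j\le k'$ and $|t|\le\ep^{-r}$.

Fix $p$ with $\max(n,2)<p<\infty$. By elliptic regularity~\cite{ADN}, $L^{-1}$ is bounded from $W^{a,p}(\Omega)$ to $W^{a+2,p}(\Omega)$ for every integer $a\ge0$. Moreover, $f$ acts smoothly on $W^{a,p}(\Omega)$ for $a\ge1$, and on $L^\infty$. Applying \eqref{ladder} $i$ times, we find that $\partial_t^ju$ is continuous and of size $O(\ep)$ in $W^{2i,p}(\Omega)$ for $j\le k'-2i$. The choice $i=k+1$ gives the estimate. The same argument, starting from Theorem~\ref{thm_main} (iii), gives the smoothness.
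\hfill$\Box$

\section{The counterexample in Theorem~\ref{thm_counter}}

By Corollary~\ref{cor}, $u$ is smooth up to the boundary, and $\|u(t)\|_{H^5(\Omega)}\le C\ep$ for $|t|\le\ep^{-r}$. The function
\[
A_Du=-\partial_t^2u-mu+u^2
\]
vanishes on $\partial\Omega$, and so do its time derivatives. Thus $u(t)\in\cD(A_D^2)$, and \eqref{product} gives
\[
A_D^2u=-\partial_t^2A_Du-mA_Du+2uA_Du-2|\nabla u|^2 .
\]
Denoting the normal derivative by $\partial_\nu$, we obtain
\begin{equation}\label{trace}
A_D^2u=-2|\partial_\nu u|^2\qquad\text{on }\partial\Omega .
\end{equation}
We use two facts from \cite[Chapter~1, section~11]{LM}. First, $H^s_2(A_D)=H^s(\Omega)$ for $0\le s<1/2$. Applied to $A_D^2u$, this proves the bound for $s<9/2$. Second, every $g\in H^{1/2}_2(A_D)$ satisfies
\[
\int_\Omega\frac{|g(x)|^2}{{\rm dist}(x,\partial\Omega)}\,dx<\infty .
\]
By \eqref{trace}, it follows that $u(t)\notin H^{9/2}_2(A_D)$ whenever $\partial_\nu u(t)\not\equiv0$.

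Let $v(t):=\cos(t\Lambda)v_0$. Let $e\ne0$ be the projection of $v_0$ on some eigenspace, with eigenvalue $\lambda_j$. Rellich's identity
\[
\int_{\partial\Omega}(x\cdot\nu)|\partial_\nu e|^2\,dS=2\lambda_j\|e\|_{L^2}^2
\]
shows that $\partial_\nu e\not\equiv0$. The mean of $2\cos(\omega_jt)v(t)$ over $[0,T]$ converges to $e$ in $H^2(\Omega)$ as $T\to\infty$. Hence $\partial_\nu v(t_0)\not\equiv0$ for some $t_0>0$. By Duhamel's formula,
\[
\|u(t_0)-\ep v(t_0)\|_{H^2(\Omega)}\le C\int_0^{t_0}\|u(t)^2\|_{H^1_0(\Omega)}\,dt\le C\ep^2 .
\]
By the trace theorem, $\partial_\nu u(t_0)\not\equiv0$ for all small $\ep>0$. This proves Theorem~\ref{thm_counter}.
\hfill$\Box$

\section{Exceptional masses}

In this section we prove Lemma~\ref{lem_NR}. Distinct eigenvalues may be arbitrarily close to each other, and only the gaps \eqref{cuts} will be used. A countable union of sets of dimension zero has dimension zero. We may therefore fix $Q$ and a compact interval $I\subset(-\lambda_1,\infty)$. Constants in this section depend only on $A$, $Q$ and $I$.

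Let $\mathcal F_H$ be the family of the sums in Lemma~\ref{lem_NR}, regarded as functions of the mass:
\[
\phi(m)=\sum_a\varsigma_a(\lambda_{j_a}+m)^{1/2}.
\]
These families increase with $H$, and $\#\mathcal F_H\le C2^{CH}$ by Lemma~\ref{lem_GN}.

\medskip
Step 1. We show that for $\phi\in\mathcal F_H$ and $m\in I$
\begin{equation}\label{der}
\max_{1\le l\le Q}|\phi^{(l)}(m)|\ge\beta:=c2^{-CH}.
\end{equation}
Let $i\le H$ be such that the index of $\phi$ at $\mu_i$ is non-zero. The points $x_a:=(\lambda_{j_a}+m)^{-1}$ lie in an interval $[c4^{-H},C]$. On this interval, the function
\[
g(x):=x^{-1/2}\chi_0\Big(\frac{x^{-1}-m-\mu_i}{c_02^{-ni}}\Big)
\]
has $C^Q$ norm at most $C2^{CH}$. By \eqref{cuts}, $x_a^{1/2}g(x_a)$ equals $1$ if $\lambda_{j_a}>\mu_i$, and $0$ otherwise.

Let $P(x)=\sum_{l<Q}b_lx^l$ be the Lagrange interpolation polynomial of $g$ at the distinct points among the $x_a$. A divided difference of $g$ of order $l$ is bounded by $\sup|g^{(l)}|$. So Newton's formula gives $|b_l|\le C2^{CH}$, however close the points are. On the other hand,
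\[
\phi^{(l+1)}(m)=\kappa_l\sum_a\varsigma_ax_a^{l+1/2}
\]
with numerical constants $\kappa_l\ne0$. Since the index is a non-zero integer,
\[
1\le\Big|\sum_a\varsigma_ax_a^{1/2}P(x_a)\Big|=\Big|\sum_{l<Q}\frac{b_l}{\kappa_l}\phi^{(l+1)}(m)\Big| .
\]
This proves \eqref{der}.

\medskip
Step 2. We cover the set where $\phi$ is small. The derivatives of $\phi$ of orders $1,\dots,Q+1$ are bounded by $C$ on $I$. So $I$ is a union of at most $C/\beta$ intervals, on each of which $|\phi^{(l)}|\ge\beta/2$ for one fixed $l\in\{1,\dots,Q\}$.

Let $0<\xi\le\beta$. In such an interval, $\{|\phi|\le\xi\}$ has at most $2Q+1$ components, by Rolle's theorem. If a component has length $a$, then the $l$-th difference of $\phi$ with step $a/l$ shows that $(a/l)^l\beta/2\le2^l\xi$. Hence $a\le C(\xi/\beta)^{1/Q}$.

Consequently there is $C_2$ such that, for $\gamma>C_2$ and large $H$, the set
\[
\mathcal M_{\gamma,H}:=\big\{m\in I\ \big|\ |\phi(m)|\le2^{-\gamma H}\text{ for some }\phi\in\mathcal F_H\big\}
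\]
is covered by $C2^{C_2H}$ intervals of length at most $C2^{-(\gamma-C_2)H/Q}$.

\medskip
Step 3. By Step 2, the set $\limsup_{H\to\infty}\mathcal M_{\gamma,H}$ has Hausdorff dimension at most $QC_2/(\gamma-C_2)$. The intersection of these sets over all integers $\gamma>C_2$ therefore has dimension zero.

Suppose that $m\in I$ lies outside this intersection. Then there exist $\gamma$ and $H_0$ such that $|\phi(m)|>2^{-\gamma H}$ for all $H\ge H_0$ and $\phi\in\mathcal F_H$. Since $\mathcal F_H\subset\mathcal F_{H_0}$ for $H\le H_0$, Lemma~\ref{lem_NR} holds with $c=2^{-\gamma H_0}$.
\hfill$\Box$

\end{document}
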